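\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Failure of Landau damping for smooth and Gevrey data}
\author{Claude}
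\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}

We prove that nonlinear Landau damping fails for small smooth data on $\TT^d\times\RR^d$, $d\ge2$. Arbitrarily close to the Maxwellian, in any weighted Sobolev norm and in Gevrey-$\gamma$ norms with $\gamma<\frac1{3d+4}$, there are nonnegative data for the Vlasov-Poisson system whose electric field is stationary and nonzero after a finite time. The proof prescribes the field and solves for the initial datum, using two plasma echoes in different directions.

\section{Introduction}

Consider the Vlasov-Poisson system
\begin{equation}\label{VP}
\pa_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla\phi,\qquad -\Delta\phi=\kappa(\rho-\bar\rho),
\end{equation}
for $x\in\TT^d=(\RR/2\pi\ZZ)^d$ and $v\in\RR^d$. Here $\rho=\int f\,dv$, $\bar\rho$ is its mean, and $\kappa=1$ (plasmas) or $\kappa=-1$ (gravitation). We take data $\mu(v)+f^0(x,v)$ and assume, for some $p>d$, that
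\begin{itemize}
\item $\mu\ge0$, $\mu(-v)=\mu(v)$ and $\int\mu\,dv=1$;
\item $|\pa^\alpha\mu(v)|\le C^{|\alpha|+1}|\alpha|!\,\jp v^{-p-1}$ for all $\alpha$.
\end{itemize}
The Maxwellian satisfies these conditions for every $p$.

Near a Penrose stable equilibrium the linearized field decays \cite{Landau}. Mouhot and Villani \cite{MV} proved the nonlinear statement for analytic perturbations. It was extended to Gevrey-$\gamma$ perturbations, $\gamma>\frac13$, by Bedrossian, Masmoudi and Mouhot \cite{BMM}, reproved by Grenier, Nguyen and Rodnianski \cite{GNR}, and extended to $\gamma=\frac13$ by Ionescu, Pausader, Wang and Widmayer \cite{IPWW}. The case of Sobolev or $C^\infty$ perturbations is left open in \cite{GNR}.

Two kinds of negative results are known. Lin and Zeng \cite{LZ} found undamped BGK waves in every $H^s$ neighborhood of $\mu$ for $s<\frac32$, and showed that there are none in small neighborhoods for $s>\frac32$. At higher regularity, plasma echoes produce growth of norms: see Bedrossian \cite{Bed}, Zillinger \cite{Zil} for a linearized problem, and Zhao and Zi \cite{ZZ} with weak collisions. The closest result is due to Luo \cite{Luo}, who constructs small data, just below Gevrey-$\frac13$, for which $f(t,x+vt,v)$ is unbounded in $H^{1000}$. In that solution the profile still converges in $H^{18}$ and the field still tends to zero, as it does for the echo solutions of \cite{GNR2}.

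We show that the damping itself can fail.

\begin{theorem}\label{theo}
Let $d\ge2$, $p>d$ and $0<\gamma<\frac1{2p+4}$. For every $\eps>0$ there is $f^0$ of zero mass, with $\mu+f^0\ge0$ and
\begin{equation}\label{small}
|\pa^\alpha_{x,v}f^0|\le\eps^{|\alpha|+1}(|\alpha|!)^{1/\gamma}\jp v^{-p}\qquad\text{for all }\alpha,
\end{equation}
such that the solution of \eqref{VP} with datum $\mu+f^0$ is global and smooth, and
$$E(t,x)=E_*(x_1)\,e_1\qquad\text{for all sufficiently large }t,$$
where $E_*\not\equiv0$. In particular $E$ does not tend to zero, and $f(t,x+vt,v)$ has no limit in $L^1$.
\end{theorem}

The last assertion follows from the Riemann-Lebesgue lemma. Since $\jp v^{d-p}\in L^2$ for $p>\frac{3d}2$, we obtain the following statement in the norm of \cite[Theorem 1.1]{GNR}.

\begin{corollary}\label{coro}
Let $d\ge2$ and let $\mu$ be the Maxwellian. If $\gamma<\frac1{3d+4}$, then for all $\lambda,\eps>0$ there is $f^0$ of zero mass, with $\mu+f^0\ge0$ and
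$$\sum_{|j|\le d}\sum_{k\in\ZZ^d}\int_{\RR^d}e^{2\lambda\jp{k,\eta}^\gamma}|\pa^j_\eta\widehat{f^0}(k,\eta)|^2\,d\eta\le\eps,$$
whose electric field does not tend to zero. The same holds in every Sobolev norm with polynomial weights.
\end{corollary}

The proof rests on the following observations.
\begin{itemize}
\item Once the field is given, \eqref{VP} is linear in $f$. We construct the field first and the datum afterwards, so the instability of the solution never has to be estimated.

\item In the presence of a small carrier wave $\cos x_1$, the mode $k+1$ of the field produces a much larger echo in the mode $k$. This is the chain of \cite{Bed,Zil,Luo}. We use it backwards, to cancel each error in the Poisson equation by a smaller field in the next mode. A kick of the particles at a late time can thus be produced by a tiny datum.

\item A first kick, in the direction $x_1$, leaves small oscillations in the homogeneous part of $f$, as in \cite{Luo}. We tune them so that BGK waves \cite{BGK} bifurcate from the new homogeneous state, as in \cite{LZ}.

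\item The carrier is still present and would interact with the BGK wave. A second kick, in the direction $x_1+x_2$, removes it from the $(x_1,v_1)$ marginal. This kick is a M\"obius map of the circle, which creates no later echo. M\"obius maps play a related role for coupled oscillators \cite{MMS}.

\item After the second kick, a small BGK wave in $(x_1,v_1)$ can be added exactly. The rest of $f$ is mixed in the other variables and has no effect on the field.
\end{itemize}

One would like to know whether the field can fail to decay for every $\gamma<\frac13$ and in every dimension. We do not settle this: the case $d=1$ and the range $\frac1{3d+4}\le\gamma<\frac13$ remain open. Our restriction on $\gamma$ comes mainly from the need for a carrier that is constant over a wide range of velocities, and therefore of small amplitude.

Section 2 introduces the spaces. Section 3 studies transport by a given field, and Section 4 constructs a self-consistent kick. Theorem \ref{theo} is proved in Section 5.

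\section{Gevrey spaces}

Fix $q\in(p,p+1)$ and $\sigma,\tau,\delta$ such that
\begin{equation}\label{expo}
0<\delta<1,\qquad 3+2\delta+(2+\delta)q<\tau<\sigma-1<\tfrac1\gamma-1 .
\end{equation}
This is possible since $2p+4<1/\gamma$. Set $\vartheta=1+\delta/2$ and $w=\jp v^{-q}$. We normalize Fourier transforms by $g=\sum_k\int\widehat g(k,\eta)e^{i(k\cdot x+\eta\cdot v)}d\eta$. A function is called \emph{symmetric} if $g(-x,-v)=g(x,v)$.

Let $\cG$ be the space of real functions such that, for some $C$,
$$|\pa^\alpha g|\le C^{|\alpha|+1}(|\alpha|!)^\sigma w\qquad\text{for all }\alpha .$$
We say that $g_n\to g$ in $\cG$ if this holds with a common $C$ and $g_n\to g$ locally uniformly. Open sets are understood in the sequential sense.

If $f$ solves \eqref{VP}, so does $\theta^{2-d}f(\theta t,x,v/\theta)$, and the choice $\theta=\bar\rho^{-1/2}$ makes the mean density equal to $1$. Let $\cB$ be the set of data in $\cG$ with $\bar\rho>0$ which, after this scaling, have the form $\mu+f^0$ with $f^0$ satisfying \eqref{small} up to a factor less than $1$. As $\sigma<1/\gamma$ and $q>p$, the set $\cB$ is an open neighborhood of $\mu$ in $\cG$. It suffices to find a nonnegative solution that starts in $\cB$ and has the required field.

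The next lemma is a standard propagation of regularity.

\begin{lemma}\label{lem-stab}
Let $f$ solve \eqref{VP} on $[0,t_*]$, with $\nabla_xE$ bounded and $f(t)\in\cG$ for one $t$. Then $f$ is bounded in $\cG$ on $[0,t_*]$. If $f_n^*\to f(t_*)$ in $\cG$, then for large $n$ the solution with $f_n(t_*)=f_n^*$ exists on $[0,t_*]$, and $f_n(0)\to f(0)$ in $\cG$.
\end{lemma}

\begin{proof}
Let $M_n(t)=\max_{|\alpha|=n}\|w^{-1}\pa^\alpha f\|_\infty$. Then $M_0$ and $M_1$ are bounded, by the method of characteristics. Since $\|\pa^\alpha E\|_\infty\le CM_{|\alpha|}$, we have for $n\ge2$
$$|M_n'|\le CnM_n+C\sum_{j=2}^{n-1}\binom njM_jM_{n-j+1}.$$
Set $z_n=M_nr^{n-1}/(n!)^\sigma$, with $r=r(t)$ decreasing in the direction of evolution. As $\binom nj\ge n-j+1$, the $j$th term of the sum, multiplied by $r^{n-1}/(n!)^\sigma$, is at most $(n-j+1)z_jz_{n-j+1}$. Every partial sum $\Sigma$ of $\sum_{n\ge2}z_n$ therefore satisfies
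$$\Sigma'\le\Big(C+C\Sigma-\frac{|r'|}{2r}\Big)\sum nz_n .$$
If $r$ is initially so small that $\Sigma\le\frac12$, and $|r'|=4Cr$, then $\Sigma\le\frac12$ throughout. This proves the first claim.

For the second claim, $f_n^*\to f(t_*)$ in $C^1$ with weight $\jp v^{q_1}$, for $d<q_1<q$. Gronwall's lemma for $f_n-f$ in this norm, with the classical local theory, gives existence and convergence on $[0,t_*]$, and a uniform bound on $\nabla_xE_n$. The first part then gives a uniform bound in $\cG$.
\end{proof}

We say that $g\in\cG$ is \emph{attained at time $t_*$} if some solution, bounded in $\cG$ on $[0,t_*]$ and starting in $\cB$, satisfies $f(t_*,x+vt_*,v)=g(x,v)$. By Lemma \ref{lem-stab},
\begin{equation}\label{open}
\text{the set of profiles attained at a given time is open in }\cG .
\end{equation}
We say that $g$ is \emph{quiet from $t_*$} if $\widehat g(k,kt)=0$ for all $k\ne0$ and $t\ge t_*$. A profile that is attained at $t_*$ and quiet from $t_*$ is attained at all later times.

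The \emph{marginal} of $g$ is the function of $(x_1,v_1)$ obtained by averaging in $x'=(x_2,\dots,x_d)$ and integrating in $v'=(v_2,\dots,v_d)$. For an even function $F$ of one variable, set
\begin{equation}\label{index}
I(F)=\int_\RR\frac{F'(u)}u\,du=\int_\RR\frac{F(u)-F(0)}{u^2}\,du=-\pi\int_\RR|\eta|\widehat F(\eta)\,d\eta .
\end{equation}
For symmetric $g$, let $\cI[g]=I(F)$, where $F$ is the mean in $x_1$ of the marginal of $g$. This functional is continuous on $\cG$. We call $g$ \emph{admissible} if it is symmetric, $g\ge cw$ for some $c>0$, $\kappa\cI[g]=1$, and there is $t_*$ such that $g$ is attained at $t_*$ and quiet from $t_*$.

Let $\cA$ be the class of trigonometric polynomials in $x$ whose Fourier transform in $v$ is compactly supported and Gevrey of order $\vartheta$ (that is, with $j$th derivatives bounded by $C^{j+1}(j!)^\vartheta$). Fix an even $\Gamma(v)\in\cA$ with $0\le\Gamma\le\Gamma(0)=1$ and spectrum in the unit ball. For $g\in\cG$, let $g^B$ be the convolution of $g$ with a Fej\'er kernel of order $B$ in $x$ and with $\Gamma(Bv)$, normalized to have mass one. Then $g^B\to g$ in $\cG$ as $B\to\infty$. Moreover $\Gamma(v/R)g^B\in\cA$, and $\Gamma(v/R)g^B\to g^B$ in $\cG$ as $R\to\infty$.

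\begin{lemma}\label{lem-smooth}
Let $g$ be admissible. For large $B$, a positive multiple of $g^B$ is admissible. There is also an admissible profile of the form $cw+g'$, with $g'\in\cA$, which is invariant under every translation in $x$ that preserves $g$.
\end{lemma}

\begin{proof}
The profile $g^B$ is quiet from the same time as $g$, and $\kappa\cI[g^B]\to1$. Dividing by this number and using \eqref{open} gives the first claim. Fix such a $B$ and a time $t_1>B+1$ at which this multiple of $g^B$ is attained. The profile $\Gamma(v/R)g^B+cw$ is quiet from $t_1$, and tends to $g^B$ as $R\to\infty$ and $c\to0$. Normalize it in the same way and apply \eqref{open} at time $t_1$.
\end{proof}

\section{Linear transport by a given field}

In this section and the next we work in one dimension, with variables $(y,u)\in\TT\times\RR$, and study
\begin{equation}\label{transport}
\pa_tf+u\,\pa_yf+E(t,y)\,\pa_uf=0 .
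\end{equation}

\subsection{Norms}

Let $N$ be a large integer, and set
$$T=N^\tau,\qquad t_0=\frac T{8N},\qquad W=N^{2+\delta},\qquad\eps_N=\frac{N^{3+\delta}}T .$$
By \eqref{expo}, as $N\to\infty$,
\begin{equation}\label{scales}
\eps_NW^qN^\delta\to0,\qquad T^{1/(\sigma-1)}=o(N).
\end{equation}
With $|k,\eta|=|k|+|\eta|/T$, define
$$\|F\|_{[\lambda]}=\sum_k\int e^{\lambda|k,\eta|}|F|\,d\eta,\qquad
\|F\|_*=\sum_k\int e^{|k,\eta|+\frac N{t_0}\dist(\eta,T\ZZ)}|F|\,d\eta .$$
Both exponents are subadditive in $(k,\eta)$. Let $DF=\pa_\eta(\eta F)$, which generates the dilations of the measure $F\,d\eta$. Fix an integer $J\ge q$, let $r=r_0/T$ with $r_0\in(0,1]$ to be chosen, and set
$$\|F\|_{[\lambda],J}=\sum_{j\le J}\frac{r^j}{(j!)^\vartheta}\|D^jF\|_{[\lambda]},\qquad
\tn F=\sum_{j\ge0}\frac{r^j}{(j!)^\vartheta}\|D^jF\|_* .$$

We consider fields of the form
\begin{equation}\label{field}
E(t,y)=\sum_{l\ge1}\frac{2l}t\,a(l,lt)\sin ly,
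\end{equation}
where $a$ is real and supported in $\{\eta\ge T/4,\ \eta/l\ge t_0\}$. We extend it by $a(-l,-\eta)=-a(l,\eta)$, so that the Fourier coefficients of $E$ satisfy $sE_l(s)\,ds=-i\,a(l,\eta)\,d\eta$ with $\eta=ls$. The norms of $a$ will be bounded by a small absolute constant $c_0$.

Homogeneous backgrounds $\nu(u)$ will be real and even, and will satisfy for some $c,C>0$
\begin{equation}\label{hyp-nu}
\int e^{c|\eta|}|D^j\widehat\nu|\,d\eta\le C^{j+1}(j!)^\vartheta,\qquad j\ge0 .
\end{equation}

\subsection{Expansion along paths}

The profile $g(t,y,u)=f(t,y+ut,u)$ solves $\pa_tg=-E(t,y+ut)(\pa_u-t\pa_y)g$. Let $\cU(t,s_0)$ be its propagator, and $e_{k,\eta}=e^{i(ky+\eta u)}$. Iterating Duhamel's formula gives
\begin{equation}\label{dyson}
\cU(t,s_0)e_{l_0,\eta_0}=\sum_{n\ge0}(\mp1)^n\sum_{l_1,\dots,l_n}\int e_{k,\eta}\prod_{j=1}^n\frac{\xi_j}{s_j}\,a(l_j,\eta_j)\,d\eta_j,
\end{equation}
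with the upper sign for $t>s_0$. Here the times $s_j=\eta_j/l_j$, $j\ge1$, are ordered from $s_0$ to $t$, and
$$k=\sum_{i=0}^nl_i,\qquad\eta=\sum_{i=0}^n\eta_i,\qquad\xi_j=\sum_{i<j}(\eta_i-l_is_j).$$
Each term is a \emph{path}: a frequency $(k(s),\eta(s))$ that jumps by $(l_j,\eta_j)$ at time $s_j$. The function $\xi(s)=\eta(s)-sk(s)$ is continuous, has slope $-k(s)$, and $\xi(s_j)=\xi_j$.

For $k\ne0$ we write the $k$th mode of the density as $\rho_k(t)=2\pi\varrho(k,kt)$. For solutions that are not integrable in $u$, the density is defined as the limit, in the sense of distributions in $t$, of $\int f\chi(u/R)\,du$, where $\chi$ is a Schwartz function with $\chi(0)=1$. By dominated convergence, using Lemma \ref{lem-path}(i) below, $\varrho$ is the coefficient of $e_{k,\eta}$ in \eqref{dyson} when the final time of each path is taken to be $t=\eta/k$. Thus the density is carried by the paths that end with $\xi(t)=0$. For real symmetric data, $\varrho$ is real and $\varrho(-k,-\eta)=\varrho(k,\eta)$.

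We call a path with $n\ge1$ \emph{closed} if one of its ends is at a time $\ge1$ with $\xi=0$, and the other is either of the same kind or at time $0$ with $|\xi|<1$.

\begin{lemma}\label{lem-path}
For $n\ge1$ and $N$ large, the following bounds hold with an absolute constant $C$.
\begin{enumerate}
\item[(i)] For $\lambda\le\frac12$, the $n$th term of \eqref{dyson} has norm at most $(C\|a\|_{[1]})^n$ from $\|\cdot\|_{[\lambda+1/8]}$ to $\|\cdot\|_{[\lambda]}$.
\item[(ii)] For $\lambda\le\frac34$, any part of this term made of closed paths has norm at most $(C\|a\|_{[1]})^n$ from $\|\cdot\|_{[\lambda]}$ to itself.
\item[(iii)] The $n$th term of the density generated by the datum $2\cos y$ at time $0$ is bounded in $\|\cdot\|_*$ by $C\|a\|_*^n$. For the datum $\nu$, it is bounded by $C_\nu t_0^{-1}\|a\|_*^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we bound $\prod|\xi_j|/s_j$ by a symmetric function of the jumps. The ordering of the times then gives a factor $1/n!$.

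(i) Let $X=\sum_{i\ge0}|l_i,\eta_i|$. Then $|\xi_j|\le(T+s_j)X\le5|l_j|s_jX$, since $|\eta_j|\ge T/4$. Now use $X^n/n!\le8^ne^{X/8}$.

(ii) Along a closed path, the variation of $\xi$ between the two ends is smaller than the length of the time interval. Hence the integer $k(s)$ cannot keep a strict sign, and $|k(s)|\le L=\sum_{j\ge1}|l_j|$ for all $s$. Integrating from the earlier end gives $|\xi_j|\le1+Ls_j\le2Ls_j$. Now use $(2L)^n/n!\le8^ne^{L/4}$.

(iii) We may assume $k\ge1$. Let $L_-$ be the sum of $|l_i|$ over the negative $l_i$, $i\ge0$, so that $\sum_{i\ge0}|l_i|=k+2L_-$. In the weight we therefore gain a factor $e^{-2L_-}$. With $s_0=0$, write
$$\xi(s)=\eta_0-A_+(s)+A_-(s),\qquad A_\pm(s)=\sum_{i\ge0}(l_i)_\pm(s-s_i)_+ .$$
Clearly $A_-(s)\le L_-s$. Since $\xi(t)=0$, we have $A_+(t)\le|\eta_0|+L_-t$. As $A_+$ is convex and $A_+(0)=0$, it follows that $A_+(s)\le|\eta_0|+L_-s$ for $s\le t$. Thus
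$$|\xi_j|/s_j\le X:=L_-+2|\eta_0|/t_0 .$$
For $2\cos y$ we have $\eta_0=0$, and $X^n/n!\le e^{L_-}$ concludes. For $\nu$ we have $l_0=0$, so the first factor is $|\eta_0|/s_1\le|\eta_0|/t_0$. We conclude by $X^{n-1}/n!\le e^X$ and \eqref{hyp-nu}, since $N/t_0\to0$.
\end{proof}

The proof also bounds the symmetric $n$-linear forms associated with these terms. The factors $\xi_j/s_j$ are invariant when all the $\eta_i$ are dilated together. So is the ordering of the times, provided that the ends of the paths are at $0$, $\eta_0/l_0$ or $\eta/k$. In that case $D$ acts by the Leibniz rule, and \emph{the bounds of Lemma \ref{lem-path} also hold in the norms $\|\cdot\|_{[\lambda],J}$ and $\tn\cdot$.}

\subsection{Prescribing the density}

A very small error in the density can be removed by changing the datum, without changing the field. The construction is a filtered back-projection along the characteristics.

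\begin{lemma}\label{lem-back}
Let $\tn a\le c_0$. Let $R$ be real, with $R(-k,-\eta)=R(k,\eta)$, supported in $\{\eta/k\ge2\}$, and $\|R\|_{[1/2],J}\le e^{-N/3}$. For $N$ large there is a real symmetric datum $h_1$ whose density $\varrho$ equals $-R$ for $t\ge2$, and
\begin{equation}\label{h1}
\sum_{j\le J}\|\pa_\eta^j\widehat h_1\|_{[3/8]}\le e^{-N/4}.
\end{equation}
In this norm, $h_1$ depends continuously on $(a,R)$.
\end{lemma}

\begin{proof}
For $P$ supported in $\{\eta/l\ge1\}$, let
$$\mathsf BP=\sum_l\int P(l,\eta)\,\cU(0,\eta/l)e_{l,\eta}\,d\eta .$$
The profile with datum $\mathsf BP$ is given by the same formula with $\cU(t,\eta/l)$. For $t\ge1$, its density is therefore $P+\mathsf KP$, where $\mathsf K$ is a sum over closed paths.

Let $\Pi$ be a smooth even multiplier in $\eta$, equal to $1$ for $|\eta|\le\frac12$ and supported in $|\eta|<1$. Then $\Pi\mathsf B$ is a sum over closed paths, since the term $n=0$ has $|\eta|\ge1$. So is the map $\mathsf D$ that sends a datum with spectrum in $|\eta|<1$ to its density for $t\ge1$.

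Let $\zeta(t)$ be smooth, equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. By Lemma \ref{lem-path}(ii), the operator $\zeta(\eta/k)(\mathsf K-\mathsf D\Pi\mathsf B)$ has norm at most $\frac12$ for $\|\cdot\|_{[1/2],J}$ if $c_0$ is small. We can thus solve
$$P+\zeta\,(\mathsf K-\mathsf D\Pi\mathsf B)P=-R$$
by a Neumann series. The datum $h_1=(1-\Pi)\mathsf BP$ has the required density. By Lemma \ref{lem-path}(i), $\|\widehat h_1\|_{[3/8],J}\le Ce^{-N/3}$. Since $\widehat h_1$ is supported in $|\eta|\ge\frac12$, and $1/r$ is polynomial in $N$, this gives \eqref{h1}.
\end{proof}

The bound \eqref{h1} implies $\jp u^J|\pa^\alpha h_1|\le Ce^{-N/4}(CT)^{|\alpha|}|\alpha|!$. Now $\sup_n(CT)^n/(n!)^{\sigma-1}\le\exp(C'T^{1/(\sigma-1)})$. Hence, by \eqref{scales}, uniformly in $\alpha$,
\begin{equation}\label{h1-gev}
|\pa^\alpha h_1|\le o(1)(|\alpha|!)^\sigma\jp u^{-q}.
\end{equation}

\subsection{Localization of the carrier}

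The datum $\cos y$ does not decay in $u$, and we replace it by $\Theta(u)\cos y$. Let $\varphi$ be an even Schwartz function with $0\le\varphi\le\varphi(0)=1$ and spectrum in $[-1,1]$, and set
$$\Theta(u)=1-\big(1-\varphi(u/W)\big)^N .$$
Then $\Theta(0)=1$, the spectrum of $\Theta$ lies in $[-N/W,N/W]$, and $0\le\Theta\le\min(1,N\varphi(u/W))\le(N\varphi(u/W))^\delta$. Convolution with a fixed reproducing kernel gives the first of the following bounds, and the Cauchy-Schwarz inequality gives the second:
\begin{equation}\label{Theta}
|\pa_u^j\Theta|\le C^{j+1}N^\delta W^q\jp u^{-q},\qquad\|\widehat\Theta\|_{L^1}\le CN^{(1+\delta)/2}.
\end{equation}

\begin{lemma}\label{lem-loc}
Let $\tn a\le c_0$. For $t\ge1$, the density $R'$ generated by $(\Theta(u)-1)\cos y$ is supported in $t\ge t_0$, and $\|R'\|_{[1/2],J}\le e^{-N}$ for $N$ large.
\end{lemma}

\begin{proof}
We have $1-\Theta=\int e^{i\theta u}d\mathfrak m^{*N}(\theta)$, where $\mathfrak m$ is an even measure with total mass zero and $\int|\theta|\,d|\mathfrak m|\le C/W$. Let $Z(t,\theta)$ be the density generated by $\cos(y+\theta u)$, for $t\ge1$ and $|\theta|\le\frac12$. It is a sum over closed paths, it vanishes for $t<t_0$, and $R'=-\int Z\,d\mathfrak m^{*N}$. Each convolution with $\mathfrak m$ gains $C/W$ and costs one derivative in $\theta$. We claim that derivatives of order $j$ in $(t,\theta)$ satisfy
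\begin{equation}\label{Zder}
\|\pa^jZ\|_{[3/4]}\le C(CN)^j(j!)^\vartheta .
\end{equation}
Granting this, and absorbing powers of $\eta$ in the weight, we get
$$\|R'\|_{[1/2],J}\le N^C(CN^{1+\vartheta}/W)^N\le e^{-N}.$$

To prove \eqref{Zder}, note that the field $\pa_t^iE$ has coefficients $t^{-i}(D-2)\cdots(D-i-1)a$. Since $t\ge t_0$ and $rt_0=r_0/(8N)$, their norm $\|\cdot\|_{[1]}$ is at most $c_0(CN)^i(i!)^\vartheta$. Next put $\Lambda=t-\theta$ and $s_j=\theta+\Lambda\tau_j$, with $\tau_0=0$. As $\eta_0=l_0\theta$, we have
$$\xi_j=-\Lambda\sum_{i<j}l_i(\tau_j-\tau_i),\qquad kt-\eta=\Lambda\Big(k-\sum_{j\ge1}l_j\tau_j\Big).$$
The $n$th term of the $k$th mode of $Z$ is therefore a sum of integrals of
$$\Lambda^{2n-1}\prod_{j=1}^nE_{l_j}(\theta+\Lambda\tau_j)$$
against measures on $[0,1]^n$ that do not depend on $(t,\theta)$. A derivative of a factor $E_{l_j}$ gives $\pa_tE_{l_j}$ times a number in $[0,1]$. Taking $i$ derivatives of $\Lambda^{2n-1}$ costs at most $(2n)^i\le e^{2n}i!$. There are at most $2^{n+j}$ ways to choose how many of the $j$ derivatives fall on each factor. By the Leibniz rule and Lemma \ref{lem-path}(ii), the $n$th term of $\pa^jZ$ is bounded by $(C_1c_0)^n(CN)^j(j!)^\vartheta$, with $C_1$ absolute. Summing in $n$ gives \eqref{Zder}.
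\end{proof}

\section{Nonlinear plasma echoes}

For $b\in(-1,1)$, let
\begin{equation}\label{psi}
\psi(\theta,b)=2\sum_{l\ge1}\frac{b^l}l\sin l\theta=-2\arg(1-be^{i\theta}),\qquad
e^{-i\psi}=\frac{1-be^{i\theta}}{1-be^{-i\theta}} .
\end{equation}
When $E$ has compact support in time, the profile of a solution of \eqref{transport} is eventually equal to its datum evaluated at a point $(Y,U)(y,u)$. We call this the \emph{final profile}.

\begin{proposition}\label{prop-kick}
There is an absolute constant $b_*>0$ with the following property. Let $\nu$ satisfy \eqref{hyp-nu}. Let $b(u)$ be real and even, with $\widehat b$ compactly supported, Gevrey of order $\vartheta$, and $\|\widehat b\|_{L^1}\le b_*$. For $N$ large and $\omega\in[-1,1]$, there are a smooth field $E$, odd in $y$ and supported in $t_0\le t\le2NT$, and a real symmetric function $h$, such that
\begin{equation}\label{h-small}
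|\pa^\alpha h|\le o(1)(|\alpha|!)^\sigma\jp u^{-q}\qquad\text{as }N\to\infty,\text{ uniformly in }\alpha,\omega,
\end{equation}
and the solution of \eqref{transport} with datum $\nu+h$ satisfies $\pa_yE=\kappa(\rho-\bar\rho)$ for $t\ge2$. In addition:
\begin{enumerate}
\item[(a)] If $\omega=1$, then $U-u\to0$ and $Y-y-\psi(y+Tu,b(u))\to0$ uniformly as $N\to\infty$.
\item[(b)] If $b(0)\ne0$ and $I_0\in\RR$, then for $N$ large there is $\omega$ such that the mean $F$ in $y$ of the final profile satisfies $I(F)=I_0$.
\end{enumerate}
\end{proposition}

\subsection{Equation on the field}

We start from the datum $\nu+2\eps_N\cos y$. Let $k\ge1$. Among the paths issued from $2\cos y$ with $n=1$, the condition $s_1<\eta/k$ forces $l_0=-1$, and then $\xi_1=s_1$. Hence, for $t>0$,
$$\varrho(k,\eta)=-\eps_Na(k+1,\eta)+\eps_N\cN(a)(k,\eta)+\cM(a)(k,\eta),$$
where $\cN$ collects the terms $n\ge2$ issued from $2\cos y$, and $\cM$ is the density generated by $\nu$. By \eqref{field}, the Poisson equation reads $\varrho=\kappa k^3a/(2\pi\eta)$. It is thus equivalent to
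\begin{equation}\label{chain}
a(k+1,\eta)=\cQ(a)(k,\eta),\qquad\cQ(a)=\cN(a)+\frac{\cM(a)}{\eps_N}-\frac{\kappa k^3a}{2\pi\eps_N\eta},
\end{equation}
and the first mode of $a$ is free.

Let $\chi_0$ be a Gevrey-$\vartheta$ function with values in $[0,1]$, equal to $0$ below $\frac14$ and to $1$ above $\frac12$. Set
$$\chi(k,\eta)=\mathbf 1_{k\le N}\,\chi_0(\eta/T)\big(1-\chi_0(\eta/4NT)\big),$$
and define $\cT$ by
$$\cT(a)(1,\eta)=\omega\,\widehat b(\eta-T),\qquad\cT(a)(k+1,\eta)=\chi\,\cQ(a)(k,\eta)\quad(k\ge1).$$
The function $\cT(a)$ has the support required in \eqref{field}, with $\eta/l\le2NT$.

The first mode satisfies $\|D^j\widehat b(\cdot-T)\|_*\le C(CT)^j(j!)^\vartheta$. So $\tn{\cT(0)}\le|\omega|c_0/2$ if $b_*$ is small and $r_0$ is then chosen small depending on $b$. Raising $k$ by one costs a factor $e$ in the norms, and multiplication by $\chi$ costs a factor at most $2$ for $N$ large. By Lemma \ref{lem-path}(iii), on the ball of radius $c_0$ the three terms of $\chi\cQ$ have Lipschitz constants at most
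$$Cc_0,\qquad\frac{C_\nu}{\eps_Nt_0}=O(N^{-2-\delta}),\qquad\frac{CN^3}{\eps_NT}=O(N^{-\delta}),$$
for $\tn\cdot$ as well as for $\|\cdot\|_*$. If $c_0$ is small, $\cT$ is therefore a $\frac12$-contraction of this ball for both norms. Its fixed point $a$ is continuous in $\omega$, and $\tn a\le c_0|\omega|$.

The remaining error in the Poisson equation is $R=\eps_N(1-\chi)\cQ(a)$, which is supported in $\eta/k\ge t_0$. Where $\chi\ne1$, we have either $k>N$, or $\eta>NT$, or $t_0\le\eta<T/2$. In each case the weight of $\|\cdot\|_*$ exceeds that of $\|\cdot\|_{[1/2]}$ by a factor at least $e^{N/2}$. Hence $\|R\|_{[1/2],J}\le Ce^{-N/2}$.

Apply Lemma \ref{lem-back} to $R+2\eps_NR'$, with $R'$ given by Lemma \ref{lem-loc}, and set
$$h=2\eps_N\Theta(u)\cos y+h_1 .$$
For the datum $\nu+h$, the Poisson equation holds exactly for $t\ge2$. The bound \eqref{h-small} follows from \eqref{scales}, \eqref{h1-gev} and \eqref{Theta}.

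\subsection{Shape of the kick}

We prove (a). Let $\omega=1$, and define
$$a^M(l,\eta)=\frac1l\,\widehat b^{\,*l}(\eta-lT),\qquad l\ge1 .$$
The corresponding field $E^M$ is supported in $|t-T|\le C$, and satisfies
\begin{equation}\label{EM}
\int tE^M(t,y+ut)\,dt=\psi(y+Tu,b(u)).
\end{equation}
For $N$ large, the weight of $\|\cdot\|_*$ is at most $e^{3|l|}$ on the support of $a^M$. So $\|a^M\|_*\le c_0$ if $b_*$ is small.

We claim that the density generated by $2\cos y$ in the field $E^M$ tends to zero in $\|\cdot\|_*$. Fix $n$ and $l_0,\dots,l_n$, with sum $k\ge1$. Then
$$s_j=T+O(1),\qquad\frac\eta k=\frac{k-l_0}k\,T+O(1),\qquad\frac{\xi_j}{s_j}=-l_0+O(1/T).$$
For $N$ large, the condition $s_n<\eta/k$ thus holds exactly when $l_0=-1$, and then $\xi_j/s_j\to1$. Summing over the permutations of the jumps removes the ordering of the times. In the variable $\eta-(k+1)T$, the $n$th term therefore converges in $L^1$ to the Fourier transform in $u$ of the coefficient of $e^{i(k+1)\theta}$ in $(-i\psi(\theta,b(u)))^n/n!$. The proof of Lemma \ref{lem-path}(iii) dominates each term by $C\prod_j(e^3b_*)^{|l_j|}$, which is summable, so we may sum the limits. By \eqref{psi}, $e^{-i\psi}$ has no frequency $\ge2$ in $\theta$. This proves the claim.

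The claim says that $a^M(k+1,\cdot)-\cN(a^M)(k,\cdot)\to0$ in $\|\cdot\|_*$. The other two terms of $\chi\cQ(a^M)$ and the function $(1-\chi)a^M(k+1,\cdot)$ also tend to zero. Hence
$$\|a-a^M\|_*\le2\|a^M-\cT(a^M)\|_*\to0,\qquad\int t\|E-E^M\|_\infty\,dt\to0 .$$

The characteristic $z(t)$ that equals $y+ut$ for large $t$ satisfies
$$z(t)=y+ut+\int_t^\infty(s-t)E(s,z(s))\,ds .$$
Thus $U-u=-\int E\,ds=O(1/t_0)$ and $Y-y=\int sE(s,z(s))\,ds$. The same formula gives $z(t)-y-ut\to0$ uniformly for $|t-T|\le C$. Since $\int t\|\pa_yE^M\|_\infty dt$ is bounded, (a) follows from \eqref{EM}.

\subsection{The homogeneous part}

We prove (b). By \eqref{index}, $|I(F)|\le CT\|\widehat F\|_{[1/4]}$. We expand $F$ by \eqref{dyson} and use Lemma \ref{lem-path}(i).

The datum $h_1$ contributes $o(1)$ to $I(F)$. The datum $\nu$ contributes $O(1)$, because for $n\ge1$ the first factor is $|\eta_0|/s_1\le4|l_1||\eta_0|/T$. For the carrier, the term $n=0$ has mean zero in $y$, and the terms $n\ge2$ contribute $O(\eps_NT\omega^2\|\widehat\Theta\|_{L^1})$. The term $n=1$ involves only the modes $a(\pm1,\cdot)$, and contributes
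$$2\pi\eps_N\omega\iint\frac{(s+\eta_0)^2}s\,\widehat\Theta(\eta_0)\,\widehat b(s-T)\,d\eta_0\,ds=2\pi\eps_N\omega\big(Tb(0)+O(\|\widehat\Theta\|_{L^1})\big).$$
Since $\eps_NT=N^{3+\delta}$, the bound \eqref{Theta} shows that for $\omega=\pm1/N$
$$I(F)=\pm2\pi b(0)N^{2+\delta}(1+o(1)).$$
As $I(F)$ is continuous in $\omega$, it takes the value $I_0$. This completes the proof of Proposition \ref{prop-kick}.

\section{Failure of Landau damping}

We return to dimension $d\ge2$. For $m\in\ZZ^d\setminus\{0\}$, set $y=m\cdot x$ and $u=m\cdot v$, and consider the field $m|m|^{-2}E(t,y)$, whose divergence is $\pa_yE$. Let $f$ be transported by this field and depend on $x$ only through $y$. Then its image under $v\mapsto u$ solves \eqref{transport} and has the same density.

We lift the function $h$ of Proposition \ref{prop-kick} to $h^\sharp=h(y,u)\beta_m(v^\perp)$. Here $v^\perp$ is the projection of $v$ on $m^\perp$, and $\beta_m$ is an even, compactly supported Gevrey function of order $\sigma$, normalized so that the image of $h^\sharp$ is $h$. By \eqref{h-small}, $h^\sharp\to0$ in $\cG$ and $|h^\sharp|\le o(1)w$.

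If $g'(v)\in\cA$ is even, the image $\nu$ of $cw+g'$ satisfies \eqref{hyp-nu}. This is clear for $g'$. The image of $w$ is a multiple of $\jp{u/|m|}^{-q'}$, with $q'=q-d+1>1$. Its Fourier transform is a multiple of
$$\int_0^\infty z^{(q'-3)/2}\exp\Big(-z-\frac{|m|^2\eta^2}{4z}\Big)dz,$$
which is holomorphic and $O(e^{-c|\eta|})$ for $|\arg(\pm\eta)|<\pi/8$. Cauchy's estimates then give \eqref{hyp-nu}.

\subsection{An equidistribution lemma}

Set $\Xi_k(b)=\frac1{2\pi}\int_\TT e^{ik\psi(\theta,b)/2}d\theta$. The following lemma is a variant of Archimedes' theorem that the projection of a sphere on an axis is uniform.

\begin{lemma}\label{lem-arch}
For every integer $K\ge4$ there is an even, continuous function $A:\TT\to[0,1)$ with $\sum_j|\widehat A(j)|\le C/K$, such that
$$\int_\TT\Xi_k(A(z))\,dz=0\qquad\text{for all }k\in K\ZZ\setminus\{0\}.$$
\end{lemma}

\begin{proof}
Let $\alpha_0=\pi/K$ and, for $|z|\le\pi$,
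$$A(z)=\Big(1-\frac{\cos^2\alpha_0}{\cos^2(z/K)}\Big)^{1/2}.$$
Then $A(\pm\pi)=0$ and $|A'|\le CK^{-1}(\pi^2-z^2)^{-1/2}$. So $\|A\|_{W^{1,3/2}}\le C/K$, and the Hausdorff-Young and H\"older inequalities give the bound on $\widehat A$.

Let $z$ and $\theta$ be independent and uniformly distributed on $\TT$. A change of variables shows that $A(z)^2$ has density
$$\frac{\cos\alpha_0}{2\alpha_0(1-\zeta)\sqrt{\sin^2\alpha_0-\zeta}},\qquad0<\zeta<\sin^2\alpha_0 .$$
Let $\alpha=\arg(1-Ae^{i\theta})=-\psi/2$. For $|\alpha'|<\pi/2$, we have $\alpha>\alpha'$ if and only if $-A\sin(\theta-\alpha')>\sin\alpha'$. Hence $\sin\alpha$ has the same law as $A\sin\theta$. At a point $|x|<\sin\alpha_0$, the density of this law is
$$\int_{x^2}^{\sin^2\alpha_0}\frac{\cos\alpha_0\,d\zeta}{2\pi\alpha_0(1-\zeta)\sqrt{(\sin^2\alpha_0-\zeta)(\zeta-x^2)}}=\frac1{2\alpha_0\sqrt{1-x^2}} .$$
So $\alpha$ is uniformly distributed on $[-\pi/K,\pi/K]$, and $e^{-ik\alpha}$ has mean zero for $k\in K\ZZ\setminus\{0\}$.
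\end{proof}

Fix an even $\chi_1\in C_c^\infty(-2,2)$ with $0\le\chi_1\le1$, equal to $1$ on $[-1,1]$. We fix $K$ so large that
\begin{equation}\label{K}
\|\widehat\chi_1\|_{L^1}\sum_j|\widehat A(j)|<b_* .
\end{equation}

\subsection{The first echo}

\begin{proposition}\label{prop-first}
There is an admissible profile $cw+g'$, with $g'\in\cA$, that depends on $x$ only through $Kx_1$.
\end{proposition}

\begin{proof}
Choose $g_0=cw+\Gamma(v/R)\mu^B$ in $\cB$, with $c>0$. It is a stationary solution, so it is attained at time $2$. Apply Proposition \ref{prop-kick} with $m=Ke_1$, with $\nu$ the image of $g_0$, with any $b$ such that $b(0)\ne0$, and with $\omega$ given by (b) for $I_0=\kappa/K^2$.

For $N$ large, $g_0+h^\sharp\ge cw/2$, and this profile is attained at time $2$ by \eqref{open}. For $t\ge2$, its transport by the field of Proposition \ref{prop-kick} solves \eqref{VP}. The final profile $g$ is therefore attained at time $2NT$ and quiet from that time. It is symmetric, and it is bounded below by a multiple of $w$ since $U-u$ is bounded. As $u=Kv_1$, we have $\cI[g]=K^2I_0=\kappa$. So $g$ is admissible, and Lemma \ref{lem-smooth} concludes.
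\end{proof}

\subsection{The second echo}

\begin{proposition}\label{prop-second}
There is an admissible profile whose marginal does not depend on $x_1$.
\end{proposition}

\begin{proof}
Let $g_1$ be given by Proposition \ref{prop-first}. Take $m=e_1+e_2$, so that $y=x_1+x_2$ and $u=v_1+v_2$. We use $(v_1,u,v'')$ as velocity coordinates, where $v''=(v_3,\dots,v_d)$. Write
$$g_1=g^\flat(v)+\sum_k\int e^{i(kx_1+\zeta v_1)}G_k(\zeta,u,v'')\,d\zeta .$$
The sum runs over a finite subset of $K\ZZ\setminus\{0\}$, and the $G_k$ are Schwartz functions supported in $|\zeta|\le\zeta_0$. Fix a time $t_1>\zeta_0+2$ at which $g_1$ is attained. We apply Proposition \ref{prop-kick} with $\nu$ the image of $g^\flat$, with $\omega=1$, and with a function $b$ to be chosen.

\medskip\noindent\emph{Step 1: transport of the inhomogeneous part.}
The field is parallel to $m$, so $(x_1-x_2,v_1-v_2)$ moves freely. At time $t$, the solution with datum $e^{i(kx_1+\zeta v_1)}G(u,v'')$ equals $e^{i(\zeta-kt)(v_1-v_2)/2}$ times a function of $(t,x,u,v'')$. Superpositions of such data with $k\ne0$ and $|\zeta|\le\zeta_0$ therefore have zero density for $t\ge t_1$.

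The point at which the datum is evaluated in the final profile has first coordinates $x_1+(Y-y)/2$ and $v_1+(U-u)/2$. The marginal of the final profile is thus $M_{k,\zeta}[G]\,e^{i(kx_1+\zeta v_1)}$, where
$$M_{k,\zeta}[G]=\frac1{2\pi}\iiint G(U,v'')\,e^{i[k(Y-y)+\zeta(U-u)]/2}\,dy\,du\,dv'' .$$
By Proposition \ref{prop-kick}(a), as $N\to\infty$,
\begin{equation}\label{Mlimit}
M_{k,\zeta}[G]\to\iint G(u,v'')\,\Xi_k(b(u))\,du\,dv''.
\end{equation}
The convergence is uniform for $|\zeta|\le\zeta_0$ together with all derivatives in $\zeta$, and this remains true for $G=G_k(\zeta,\cdot)$.

\medskip\noindent\emph{Step 2: choice of $b$.}
Let $\beta(u,v'')$ be an even Gevrey function of order $\sigma$, supported in the unit ball, with $\int\beta=1$. For $R\ge1$, set
$$\beta_R=\tfrac12\big(\beta(u-3R,v'')+\beta(u+3R,v'')\big),\qquad b_0(u)=A(nu)\chi_1(u/R).$$
By \eqref{K}, $\|\widehat b_0\|_{L^1}<b_*$. On the support of $\beta_R$ we have $b_0=0$, hence $\Xi_k(b_0)=1$. For $|u|\le R$, the function $\Xi_k(b_0(u))=\Xi_k(A(nu))$ tends weakly to zero as $n\to\infty$, by Lemma \ref{lem-arch}. The region $|u|>R$ contributes $O(R^{-q-1})$ to the integral in \eqref{Mlimit} for $G_k$ and its derivatives in $\zeta$.

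Given $R$, we take $n$ large. We then take $b$ as in Proposition \ref{prop-kick}, with $\widehat b$ close to $\widehat b_0$ in $L^1$, and finally $N$ large. We obtain
$$\big\|M_{k,\zeta}[G_k(\zeta,\cdot)]\big\|_{C^J_\zeta}\le CR^{-q-1},\qquad\big\|M_{k,\zeta}[\beta_R]-1\big\|_{C^J(|\zeta|\le\zeta_0)}\le\tfrac12,$$
with $C$ independent of $R$.

\medskip\noindent\emph{Step 3: exact cancellation.}
Define
$$g^c=-\beta_R(u,v'')\sum_k\int e^{i(kx_1+\zeta v_1)}\,\frac{M_{k,\zeta}[G_k(\zeta,\cdot)]}{M_{k,\zeta}[\beta_R]}\,d\zeta .$$
By Step 1, the final profile of $g_1-g^\flat+g^c$ has zero marginal. The flow commutes with conjugation and with $(x,v)\mapsto(-x,-v)$, so we may replace $g^c$ by its real symmetric part. On the support of $\beta_R$ we have $\jp v\le CR\jp{v_1}$. Step 2 therefore gives
\begin{equation}\label{gc}
|\pa^\alpha g^c|\le R^{-1}C^{|\alpha|+1}(|\alpha|!)^\sigma w .
\end{equation}

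\medskip\noindent\emph{Step 4: adjustment of $\cI$.}
Let $\varphi_*$ be an even, compactly supported Gevrey function of order $\sigma$, with $\int\varphi_*=0$ and $I(\varphi_*)\ne0$. Consider the datum
$$\widetilde g=g_1+g^c+h^\sharp+\omega'\varphi_*(v_1)\beta(u,v'').$$
The last term has zero image under $v\mapsto u$, so it has zero density at all times. By Step 1 and Proposition \ref{prop-kick}, the transport of $\widetilde g$ solves \eqref{VP} for $t\ge t_1$. Let $g_2$ be its final profile.

Only $g^\flat+h^\sharp+\omega'\varphi_*\beta$ contributes to the marginal of $g_2$. This part depends on $x$ only through $y$, so its marginal does not depend on $x_1$. The marginal is obtained by evaluating the datum at $(Y,\,v_1+(U-u)/2,\,U,\,v'')$ and integrating in $(y,u,v'')$. Derivatives in $v_1$ thus fall on the datum only. Since $U-u\to0$ and $h^\sharp\to0$, the marginals converge uniformly with two derivatives, and
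$$\cI[g_2]=\cI[g_1]+o(1)+\omega'\big(I(\varphi_*)+o(1)\big)\qquad\text{as }N\to\infty,$$
where the terms $o(1)$ do not depend on $\omega'$. We can therefore choose $\omega'=o(1)$ such that $\kappa\cI[g_2]=1$.

Finally let $R\to\infty$, with $n$, $b$ and $N$ chosen accordingly. By \eqref{gc}, $\widetilde g\to g_1$ in $\cG$ and $|\widetilde g-g_1|\le o(1)w$. For $R$ large, $\widetilde g$ is thus bounded below by a multiple of $w$, and is attained at time $t_1$ by \eqref{open}. Then $g_2$ is attained at time $2NT$ and quiet from that time, so it is admissible.
\end{proof}

\subsection{The stationary wave}

We now prove Theorem \ref{theo}. By Proposition \ref{prop-second} and the first claim of Lemma \ref{lem-smooth}, there is an admissible $g$ with spectrum in $|\eta|\le B$, whose marginal is a function $F(v_1)$. This function is even and entire, and is $O(\jp{v_1}^{-q'})$ for $|\operatorname{Im}v_1|\le2$. Write $F(v_1)=\Phi(v_1^2/2)$ with $\Phi$ entire. The function
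$$n(\phi)=\int_\RR\Phi(v_1^2/2+\phi)\,dv_1$$
is analytic near $0$, and $n'(0)=I(F)=\kappa$.

We use the classical construction of small BGK waves \cite{BGK,LZ}. The equation
$$\phi''=-\omega\kappa\big(n(\phi)-n(0)\big)$$
has, for $\omega=1$, a center at the origin with frequency $1$. It therefore has nonconstant periodic orbits that shrink to $0$, with periods $P\to2\pi$. For $\omega=(P/2\pi)^2\to1$ we obtain nonconstant $2\pi$-periodic solutions $\phi(x_1)$, which tend to $0$ uniformly in a fixed complex strip. The mean of $n(\phi)$ is $n(0)$. Hence
$$f_*(x_1,v_1)=\omega\,\Phi\big(v_1^2/2+\phi(x_1)\big)$$
is a stationary solution of the one-dimensional system, with field $E_*=-\phi'\not\equiv0$. One of the square roots of $v_1^2+2\phi$ lies within $|2\phi|^{1/2}$ of $v_1$. It follows that $f_*-F=o(1)\jp{v_1}^{-q'}$ uniformly in a fixed complex strip.

Let $t_2>B$ be a time at which $g$ is attained, and set
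$$f(t_2,x,v)=g(x-vt_2,v)+(f_*-F)(x_1,v_1)\,\frac{w(v)}{\int w\,dv'} .$$
Since $\int w\,dv'$ is a multiple of $\jp{v_1}^{-q'}$, the last term is $o(1)w$ and tends to $0$ in $\cG$. For a small enough wave, $f(t_2)$ is therefore nonnegative and, by \eqref{open}, is the value at time $t_2$ of a solution that starts in $\cB$.

For $t\ge t_2$, let $f$ be transported by the field $E_*(x_1)e_1$. Its marginal is $f_*$ at time $t_2$, hence at all later times. The variables $(x',v')$ move freely. For a Fourier mode $k'\ne0$ in $x'$, the Fourier transform of $f(t)$ in $v'$ is thus supported in $|\eta'+k't|\le B$. This set does not contain $\eta'=0$, because $t>B$, so these modes carry no density. The density of $f$ is that of $f_*$, and $f$ solves \eqref{VP} for all $t\ge t_2$.

This solution is global and smooth, it is nonnegative at all times, and it starts in $\cB$. The scaling of Section 2 completes the proof of Theorem \ref{theo}.

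\end{document}
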